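\documentclass[10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\negl}{O(d^{-\infty})}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Belief Propagation from Random Messages Does Not Attain the Kesten--Stigum Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
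The non-backtracking matrix is the linearisation of belief propagation (BP), and it detects communities in sparse block models down to the Kesten--Stigum threshold. It has been conjectured since 2011 that BP itself, started from random messages, does so too, for any number $q$ of communities.

We show that this is false for every $q\ge5$. We consider the symmetric Stochastic Block Model with large constant average degree and signal-to-noise ratio $\lambda$, normalised so that the threshold is $\lambda=1$. BP is run with the true parameters, in exact arithmetic, with random sequential updates, from an arbitrarily small but fixed random perturbation of the uniform messages. There is $\lambda_q>1$ such that, for all but countably many $\lambda\in(1,\lambda_q)$, with high probability BP does not converge and its marginals have vanishing overlap with the communities for exponentially many steps. Moreover $\lambda_q\ge(1-o(1))\,q/(2\log q)$, so that BP misses the threshold of its own linearisation by an unbounded factor.

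The proof keeps track of the laws of the messages for exponentially long times on a graph of logarithmic diameter, although the messages themselves never settle.
\end{abstract}

\section{Introduction}

Belief propagation (BP) is the algorithm that the cavity method suggests for community detection \cite{DKMZ}. It has an uninformative fixed point, at which all messages are uniform. Linearising at this point gives the non-backtracking matrix \cite{KMM}. The spectrum of that matrix was determined by Bordenave, Lelarge and Massouli\'e \cite{BLM} for the Stochastic Block Model (SBM), and by Gulikers, Lelarge and Massouli\'e \cite{GLM} for the degree-corrected model. In both cases an informative eigenvalue leaves the bulk exactly at the Kesten--Stigum threshold.

The conjecture behind these works, recalled in the introduction of \cite{GLM}, concerns the nonlinear algorithm. It says that BP with a random initialisation finds a partition correlated with the communities everywhere above the threshold, for any number of communities; see \cite{DKMZ} and the survey \cite{Abbe}. The linearisation is usually seen as a tractable substitute for a better algorithm.

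We prove that, with five or more communities, the linearisation succeeds where BP fails. Informally, in an interval above the threshold, BP leaves the uninformative fixed point and enters a state in which the messages keep fluctuating while their laws stay symmetric in the labels. We call this state the \emph{plateau}. BP remains on it for a time exponential in the number $n$ of vertices.

\subsection{Community detection background}

For two communities, efficient detection down to the threshold was first achieved in \cite{Mas,MNS18}. Abbe and Sandon \cite{AS} achieved it for any number of communities with a linearised form of BP. Other spectral results at the threshold include \cite{BLM,GLM,SM} and, recently, \cite{DM}.

Nonlinear BP has mostly been analysed as a way of improving an informative initial estimate. For two communities this gives optimal accuracy \cite{MNS16,YP}. In the dense two-community problem, Li, Fan and Wei \cite{LFW} showed that approximate message passing succeeds from a random start.

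Glassy states are expected to obstruct Langevin dynamics and simulated annealing \cite{SBC,ART}. They are generally believed to be harmless to BP run with the true parameters, because the analysis can then be restricted to the Nishimori line \cite{ART}. That the Nishimori line can be dynamically unstable was observed in \cite{CKZ}, for a different problem and by a different mechanism.

\subsection{The plateau}

Random messages carry noise of constant size and a signal of size $n^{-1/2}$. They are therefore not on the Nishimori line. Above the threshold both components grow, and the noise saturates after a bounded time, while the signal is still negligible. What matters next is the growth rate of the signal in the presence of saturated noise.

Let $\lambda=1+\epsilon$ be the signal-to-noise ratio. For large degrees and $q<6$, the expansion \eqref{eq:exp} below gives the amplification factor
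\[
1+\frac{4-q}{6-q}\,\epsilon+O(\epsilon^2).
\]
It exceeds one for $q=2,3$ and is less than one for $q=5$. The coefficient $6-q$ is familiar from the Potts glass \cite{GKS}, whose replica-symmetric solution describes the plateau. The coefficient $4-q$ also governs reconstruction on trees \cite{Sly}.

\subsection{Outline and main differences with the linear theory}

A computation on trees only describes $c\log n$ rounds of BP, for small $c$, and even the spectral method needs more rounds than that. To reach long times we study, on the fixed graph, the laws of the messages over the randomness of the update order. We show that these laws return to the plateau after \emph{any} small perturbation, and that a configuration sampled on the plateau is quickly forgotten. Together, these two facts allow the analysis to be restarted indefinitely.

Section \ref{sec:results} states the results and Section \ref{sec:prel} introduces the flow of laws. In Section \ref{sec:main} we derive Theorem \ref{th:main} from Propositions \ref{pr:stab} and \ref{pr:forget}, which are the two facts just mentioned. Section \ref{sec:gauss} contains the Gaussian computations, including the proof of Theorem \ref{th:window}. Section \ref{sec:lin} linearises the flow around the plateau, where the non-backtracking recursion reappears with a damping factor. The two propositions are proved in Sections \ref{sec:stab} and \ref{sec:forget}. The appendices contain the proofs of the random graph estimates and of a law of large numbers.

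\section{Main Results}\label{sec:results}

The vertices $V=\{1,\dots,n\}$ have independent uniform labels $\sigma_v\in\{1,\dots,q\}$. Given the labels, the edges of $G$ are present independently with probabilities
\[
\frac dn\Big(1+\theta\,\big(q1_{\sigma_v=\sigma_w}-1\big)\Big).
\]
The average degree is $d$. We put $\lambda=d\theta^2$, so that the Kesten--Stigum threshold is $\lambda=1$.

We encode a probability vector $\psi$ by $y=q\psi-1$. It lies in $\mathcal Y=\{y\in\R^q_0:\ y_a\ge-1\text{ for all }a\}$, where $\R^q_0$ is the space of vectors with zero sum. Put
\[
Y(h)_a=\frac{q\,e^{h_a}}{\sum_be^{h_b}}-1,\qquad u(y)_a=\log(1+\theta y_a).
\]
BP stores a message $y_{vw}$ on every oriented edge and a marginal $y_v$ at every vertex. Updating the vertex $v$ means setting, for all its neighbours $w$,
\begin{equation}\label{eq:bp}
y_{vw}\leftarrow Y\Big(\sum_{x\sim v,\,x\ne w}u(y_{xv})-H\Big),\qquad
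y_v\leftarrow z_v:=Y\Big(\sum_{x\sim v}u(y_{xv})-H\Big),\qquad
H=\frac{d\theta}n\sum_xy_x .
\end{equation}
These are the equations of \cite{DKMZ}, with the field $H$ accounting for the non-edges. Every vertex is updated at the rings of an independent Poisson clock of rate one. Equivalently, a uniformly random vertex is updated at each step, and one unit of time is about $n$ steps.

Initially all messages and marginals are independent with law $\nu_0$. We assume that $\nu_0$ is invariant under permutations of the labels, is not the point mass at $0$, and does not depend on $n$. With $Z$ a standard Gaussian vector in $\R^q$, let
\[
R(x)=\frac{\E|Y(\sqrt x Z)|^2}{q(q-1)},\qquad s_0=\frac{\lambda}{q-1}\int|y|^2\,d\nu_0 .
\]
For $\lambda>1$, the solution of
\begin{equation}\label{eq:ode}
\dot s_t=-s_t+\lambda qR(s_t)
\end{equation}
started at $s_0$ converges to some $s>0$ with $s=\lambda qR(s)$. We put $\kappa=1-R(s)$ and consider the condition
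\begin{equation}\label{eq:cond}
\lambda\kappa<1,\qquad \lambda qR'(s)<1 .
\end{equation}

\begin{theorem}\label{th:main}
Let $q\ge5$, $\lambda>1$ and $\nu_0$ satisfy \eqref{eq:cond}. There are $d_0,c_0>0$ such that the following holds for all $d\ge d_0$ and $\theta=\pm\sqrt{\lambda/d}$. For every continuous $\varphi:\mathcal Y\to\R$ and every $\epsilon>0$ there is $c>0$ such that, with high probability, for all $t\le e^{cn}$, all labels $a$ and all permutations $\pi$ of the labels,
\begin{equation}\label{eq:main}
\Big|\frac1n\sum_{v:\,\sigma_v=a}\big(\varphi(y_v(t))-\varphi(\pi y_v(t))\big)\Big|\le\epsilon .
\end{equation}
Further, BP does not converge: with high probability, $\frac1n\sum_v|y_v(t)-z_v(t)|^2\ge c_0$ for all $2d\le t\le e^{cn}$.
\end{theorem}

\begin{theorem}\label{th:window}
For every $q\ge5$ there is $\lambda_q>1$ such that \eqref{eq:cond} holds for all $\lambda\in(1,\lambda_q)$ outside a countable set and, given such a $\lambda$, for all but finitely many $s_0>0$. As $q\to\infty$,
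\[
\lambda_q\ge(1-o(1))\frac{q}{2\log q}.
\]
\end{theorem}

Suppose that $v$ is given a label drawn from $p(y_v)$, where $p$ is continuous and commutes with permutations of the labels. Examples are sampling from the BP marginal, and taking its largest coordinate after adding an arbitrarily small fixed amount of Gaussian tie-breaking noise. By \eqref{eq:main}, after any subexponential number of steps the fraction of correct labels is $1/q+o(1)$, under every relabelling. Thus BP does not achieve weak recovery, whereas its linearisation does for all $\lambda>1$ \cite{AS}.

The theorems have three limitations. The degree is a large constant. The initial perturbation may be arbitrarily small, but it may not shrink with $n$. Finally, \eqref{eq:main} says nothing about rules that exploit differences between coordinates of $y_v$ which vanish as $n\to\infty$.

\subsection{Notation}

A \emph{slot} is an oriented edge $vw$ or a vertex $v$; in both cases $v$ is its \emph{tail}. We let $F(e)$ be the set of oriented edges that enter the update of the slot $e$ in \eqref{eq:bp}, and write $f\to e$ for $f\in F(e)$. On oriented edges this is the non-backtracking relation. The orthogonal projection on $\R^q_0$ is $P$. For a random vector, $\Var$ is the trace of the covariance and $\sd=\sqrt{\Var}$.

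Unless stated otherwise, $K,c>0$ depend only on $q,\lambda,s$. In bounds of the form $e^{\pm cn}$, $c$ may depend on everything except $n$. Parameters are fixed in the following order: a small $\eta$; a much smaller $\eta_0$, which may depend on $s_0$; large $M$, $L$, $k$ and $\gamma$, each depending on the previous ones; and finally $d$.

We write $o(1)$ for a quantity that is as small as we please when $\eta$ is small enough and the later parameters are chosen accordingly. We write $\negl$ for a quantity that decays faster than every power of $d$, and $o_n(1)$ for one that vanishes as $n\to\infty$ with all else fixed.

\section{Preliminaries}\label{sec:prel}

\subsection{Properties of the graph}

The proofs of the next two lemmas are in Appendix \ref{app:graph}. We also use the standard fact that $G$ converges locally, in probability, to a Poisson Galton--Watson tree, together with all empirical moments of the sizes of balls.

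\begin{lemma}\label{lm:sparse}
Fix $k$ and $M\ge8$. If $\gamma$ and $d$ are large, then with high probability every set $S$ with $|S|\le d^{-\gamma}n$ has the following properties.

(i) It spans at most $2|S|$ edges.

(ii) At most $4|S|/M$ vertices have $M$ distinct incoming edges, each of which ends a non-backtracking walk of at most $k+1$ edges that starts in $S$.
\end{lemma}

The \emph{closure} of a set is obtained by repeatedly adding a vertex that has at least $\eta_0d$ neighbours in the current set. By (i), this at most doubles a set of size at most $d^{-\gamma}n/2$. In the spirit of \cite{AK}, the \emph{core} $V_0$ is the complement of the closure of $\{v:|\deg v-d|\ge\eta_0d\}$. A core vertex has degree within $\eta_0d$ of $d$, and fewer than $\eta_0d$ neighbours outside the core. By Chernoff's bound and Cauchy--Schwarz, there are only $\negl n$ vertices outside the core, and only $\negl n$ edges meet them.

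Let $A$ be the adjacency matrix and $W=\theta(A-\frac dn\mathbf 1\mathbf 1^*)$, and let $W_U$ be the restriction of $W$ to $U\times U$. Define the polynomials
\[
Q_{-1}=0,\qquad Q_0=1,\qquad Q_{j+1}(x)=xQ_j(x)-\lambda Q_{j-1}(x).
\]

\begin{lemma}\label{lm:spec}
Fix $\epsilon>0$ and $J$. If $\eta_0$ is small and $\gamma,d$ are large, then with high probability every $U\subset V_0$ with $|V\setminus U|\le d^{-\gamma}n$ satisfies
\[
-K\preceq W_U\preceq\lambda+1+\epsilon,\qquad|\langle\mathbf 1,Q_j(W_U)\mathbf 1\rangle|\le\epsilon n\quad(1\le j\le J).
\]
\end{lemma}

From now on $(G,\sigma)$ is fixed and has all the properties that we show to hold with high probability.

\subsection{The flow of laws}

Let $\rho=(\rho_e)$ be a family of laws on $\mathcal Y$ indexed by the slots. Write $m(\mu)=\int y\,d\mu$, $C(\mu)=\int yy^*d\mu$ and $H(\rho)=\frac{d\theta}n\sum_vm(\rho_v)$. Let $\cT_e(\rho)$ be the law of $Y(h_e)$, where
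\[
h_e=\sum_{f\to e}u(y_f)-H(\rho)
\]
and the $y_f\sim\rho_f$ are independent. The \emph{flow} is the solution of
\begin{equation}\label{eq:flow}
\dot\rho_e=-\rho_e+\cT_e(\rho).
\end{equation}
This is a continuous-time form of the survey equations without reweighting \cite{MM}. We write $\rho^x$ for the flow started from the point masses at a configuration $x$.

The \emph{tree process} $\tilde y$ is BP on the universal cover of $G$, with independent clocks and with the deterministic field $H(\rho(t))$. Its initial messages are lifted from $x$, or are independent with law $\nu_0$. The clock and the initial outgoing values of a vertex form its \emph{mark}. The messages entering a vertex depend on the marks in disjoint branches. Hence $\tilde y_e(t)$ has law $\rho_e(t)$, where we identify a slot with any one of its lifts. The following lemma is proved in Appendix \ref{app:lln}.

\begin{lemma}\label{lm:lln}
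Fix $d,T,r,\epsilon$. Start BP, the flow and the tree process from the same configuration, or from $\nu_0$. For each $v$ whose ball of radius $r$ is a tree, let $F_v$ be a function of the values in this ball, bounded by $1$ and $1$-Lipschitz for the maximum norm. Then, for large $n$, with probability at least $1-e^{-cn}$, for all $t\le T$,
\[
|H(t)-H(\rho(t))|\le\epsilon,\qquad\Big|\frac1n\sum_v\big(F_v(y(t))-\E F_v(\tilde y(t))\big)\Big|\le\epsilon .
\]
The bound is uniform in the starting configuration and in the functions $F_v$.
\end{lemma}

\subsection{The plateau set}

Differences of laws are viewed as functionals on $C^4(\mathcal Y)$ that vanish on constants, with the dual norm $|\cdot|$. The maps $m,C,H$ extend linearly to such functionals. For a family $\delta=(\delta_e)$ of them we put
\[
\|\delta\|^2=\frac1n\sum_{v\in V_0}\Big(|\delta_v|^2+\sum_{w\sim v}|\delta_v-\delta_{vw}|^2\Big)+\frac1n\sum_{v\notin V_0}\Big(|\delta_v|^2+\sum_{w\sim v}|\delta_{vw}|^2\Big).
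\]
For a slot $e$ let
\[
b_e=\theta\sum_{f\to e}m(\delta_f)-H(\delta),\qquad\Sigma_e=\theta^2\sum_{f\to e}C(\delta_f),\qquad N_e(\delta)=|b_e|+\Big(\theta^2\sum_{f\to e}|\delta_f|^2\Big)^{1/2}.
\]
Writing $\delta_{wv}=\delta_w-(\delta_w-\delta_{wv})$ for $w\in V_0$, and using $\|W_{V_0}\|\le K$ and Cauchy--Schwarz, we get
\begin{equation}\label{eq:N}
\frac1n\sum_{v\in V_0}N_v(\delta)^2\le K\|\delta\|^2 .
\end{equation}

Fix $K_0$ such that always $|\cT_v-\cT_{vw}|\le K_0|\theta|/2$. A family is \emph{coherent} if $|\rho_v-\rho_{vw}|\le K_0|\theta|$ for all $vw$. The flow preserves coherence, and every flow is coherent from time $d$ on. A family is \emph{symmetric} if all its laws are invariant under permutations of the labels. In that case $m(\rho_e)=0$ and $C(\rho_e)=c_eP$ for a scalar $c_e$. The \emph{plateau set} $\cP$ consists of the coherent symmetric families with $|\lambda c_e-s|\le\eta$ for all slots with tail in $V_0$.

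\begin{lemma}\label{lm:plateau}
The flow preserves $\cP$. The flow started from $\nu_0$ is symmetric at all times and lies in $\cP$ from time $d$ on.
\end{lemma}
\begin{proof}
Symmetry is clearly preserved. For a symmetric family and a slot $e$ with tail in $V_0$, the vector $Ph_e$ is a sum of independent centred terms of size $O(\theta)$. Its covariance is $(s'+O(\theta))P$, where $s'=\theta^2\sum_{f\to e}c_f$. By Lindeberg's argument, the scalar $c_e'$ of $\cT_e(\rho)$ satisfies $\lambda c'_e=\lambda qR(s')+O(\theta)$. Also, $s'$ is within $K\eta_0$ of an average of the numbers $\lambda c_f$ over edges with tail in $V_0$.

The function $R$ is non-decreasing: if $\Lambda(\beta)=\log\sum_ae^{\beta Z_a}$, then $\Lambda(2\beta)-2\Lambda(\beta)$ is non-decreasing by convexity. So $0\le\lambda qR'\le1-c$ near $s$. Hence $|\lambda c_e-s|\le\eta$ is preserved when $\eta_0,|\theta|\ll\eta$.

For the flow started from $\nu_0$, choose $t_1$ with $|s_{t_1}-s|\le\eta/2$. Gronwall's inequality gives $|\lambda c_e(t_1)-s_{t_1}|\le Ke^{Kt_1}(\eta_0+|\theta|)\le\eta/2$ on the core.
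\end{proof}

Given $\rho$ and $\rho^*\in\cP$, we call a core vertex $v$ \emph{regular} if $N_v(\rho-\rho^*)\le2\eta$. Then, under any convex combination of $\rho$ and $\rho^*$, the vector $Ph_v$ has mean $o(1)$ and covariance $sP+o(1)$. By the central limit theorem,
\begin{equation}\label{eq:clt}
\E g(h_v)=\E g(\sqrt sZ)+o(1)\|g\|_{C^1}\qquad\text{whenever }g=g\circ P .
\end{equation}

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

The proof rests on two propositions, which are proved in Sections \ref{sec:stab} and \ref{sec:forget}.

\begin{proposition}[Stability]\label{pr:stab}
Let $\rho$ and $\rho^*$ be flows such that $\rho(0)$ is coherent, $\rho^*(0)\in\cP$ and $\|\rho(0)-\rho^*(0)\|\le d^{-\gamma}$. Then $\|\rho(t)-\rho^*(t)\|=\negl$ for all $t\ge d$. Moreover, for every $\epsilon>0$ there is $T_\epsilon$, independent of $n$ and of the flows, such that $\|\rho(t)-\rho^*(t)\|\le\epsilon$ for all $t\ge T_\epsilon$ when $n$ is large.
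\end{proposition}

\begin{proposition}[Loss of memory]\label{pr:forget}
Consider a tree process with flow $\bar\rho$. Let $T\ge d$ and assume that $\dist(\bar\rho(t),\cP)=\negl$ for $T\le t\le T+d$. Let $\rho_e(t)$ be the conditional law of $\tilde y_e(t)$ given the history up to time $T$. Then

(i) $\frac1n\sum_v\E|\tilde y_v(T)-\tilde z_v(T)|^2\ge c$;

(ii) $\E\|\rho(T+d)-\bar\rho(T+d)\|^2=\negl$.
\end{proposition}

Define the set of configurations
\[
\mathcal A=\{x:\ \dist(\rho^x(d),\cP)<d^{-\gamma}\}.
\]
We claim that BP started from any $x\in\mathcal A$, or from $\nu_0$, satisfies
\begin{equation}\label{eq:return}
\mathbb P(y(2d)\in\mathcal A)\ge1-e^{-cn}.
\end{equation}
Let $\bar\rho$ be the corresponding flow. By Proposition \ref{pr:stab} and Lemma \ref{lm:plateau}, $\dist(\bar\rho(t),\cP)=\negl$ for $t\ge2d$. So Proposition \ref{pr:forget} applies with $T=2d$. Put $x'=y(2d)$. It suffices to show that $\|\rho^{x'}(d)-\bar\rho(3d)\|<d^{-\gamma}/2$ with probability $1-e^{-cn}$.

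Apply Lemma \ref{lm:lln} from time $0$ and, by the Markov property, from time $2d$. With probability $1-e^{-cn}$, the fields $H(\rho^{x'}(t))$ and $H(\bar\rho(2d+t))$, $t\le d$, are both within $\epsilon$ of the actual field, and hence within $2\epsilon$ of each other. In computing $\rho^{x'}(d)$ at a vertex $v$, we may therefore replace the first field by the second. We may also ignore all vertices at distance more than $r$ from $v$, and discard those $v$ whose ball contains a cycle or a degree larger than $D$. By the chain estimates of Appendix \ref{app:lln}, the resulting error in $\|\rho^{x'}(d)-\bar\rho(3d)\|^2$ is arbitrarily small if $r,D$ are large and $\epsilon$ is small, uniformly in $x'$ and in large $n$.

What remains is an average of bounded Lipschitz local functions of $x'$. By Lemma \ref{lm:lln}, it is close to its expectation under the tree process. Up to the same errors, that expectation is the quantity in Proposition \ref{pr:forget}(ii). This proves \eqref{eq:return}.

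By a union bound, with high probability $y(2dj)\in\mathcal A$ for all $1\le j\le e^{cn}$. To prove \eqref{eq:main} we may assume that $\varphi$ is smooth. Put $T'=2d+T_\epsilon$. If $t\le T'+2d$, the flow from $\nu_0$ is symmetric, so that $\E\varphi(\tilde y_v(t))=\E\varphi(\pi\tilde y_v(t))$, and Lemma \ref{lm:lln} gives \eqref{eq:main}. Otherwise choose $j\ge1$ with $t-2dj\in[T',T'+2d]$. By Proposition \ref{pr:stab}, the flow from $y(2dj)$ is within $\epsilon$ of a symmetric family at time $t-2dj$. Lemma \ref{lm:lln} then bounds the left side of \eqref{eq:main} by a constant multiple of $\epsilon$, with failure probability $e^{-cn}$ for each $j$. A union bound over $j$ gives \eqref{eq:main}, after decreasing $\epsilon$ and $c$.

The last assertion of the theorem follows in the same way from Proposition \ref{pr:forget}(i), applied with $T\in[2d,4d]$. \qed

\section{The Gaussian plateau}\label{sec:gauss}

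In this section $\psi=(1+Y)/q$ is evaluated at a Gaussian vector, and $p_j=\sum_a\psi_a^j$. For $b\in\R^q_0$ and a symmetric matrix $\Sigma$ with zero row sums, let
\[
\cL_{b,\Sigma}\,g=\big(b-\tfrac12\diag\Sigma\big)\cdot\nabla g+\tfrac12\tr(\Sigma\nabla^2g).
\]
From $\partial_c\psi_a=\psi_a(1_{a=c}-\psi_c)$ one finds
\begin{equation}\label{eq:L}
\cL_{0,\Sigma}(\psi_a\psi_b)=\psi_a\psi_b\big(\Sigma_{ab}-2(\Sigma\psi)_a-2(\Sigma\psi)_b+3\psi^*\Sigma\psi\big).
\end{equation}
Taking $\Sigma=P$ gives
\begin{equation}\label{eq:Rprime}
qR'=\frac{q^2}{q-1}\,\E[p_2-4p_3+3p_2^2].
\end{equation}
By symmetry, we also have $\E\nabla Y(\sqrt xZ)=(1-R(x))P$.

\subsection{Proof of Theorem \ref{th:window}}

Expanding \eqref{eq:Rprime} at $x=0$ gives
\begin{equation}\label{eq:exp}
R(x)=\frac xq+\frac{q-6}{2q^2}x^2+O(x^3),\qquad R(x)-\frac x{q+x}=\frac{q-4}{2q^2}x^2+O(x^3).
\end{equation}
So for $q\ge5$ the number $x_q=\inf\{x>0:R(x)\le x/(q+x)\}$ is positive. Put $\lambda_q=1+x_q/q$.

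Let $s=\lambda qR(s)>0$. Then $\lambda\kappa=\lambda-s/q=s(1-R(s))/(qR(s))$. If $\lambda\kappa\ge1$, the last expression gives $R(s)\le s/(q+s)$, so $s\ge x_q$. The middle expression then gives $\lambda\ge\lambda_q$. Thus $\lambda\kappa<1$ whenever $\lambda<\lambda_q$.

The function $x/(qR(x))$ is analytic on $(0,\infty)$, tends to $1$ at $0$ and to $\infty$ at $\infty$. It has countably many critical values, and takes each value $\lambda>1$ finitely often. If $s_0$ is not an equilibrium of \eqref{eq:ode}, then $s$ attracts from one side, so $\lambda qR'(s)\le1$. Equality forces $\lambda$ to be a critical value. This proves the first assertion.

For the second, fix $\epsilon>0$ and let $q$ be large. Gaussian integration by parts gives
\[
\sqrt x\,(1-1/q)(1-R(x))=\E\langle Z,\psi\rangle\le\E\max_aZ_a\le\sqrt{2\log q}.
\]
Hence $R(x)>x/(q+x)$ as soon as $(q+x)\sqrt{2\log q/x}<q-1$. This holds at $x=3\log q$ and at $x=(1-\epsilon)q^2/(2\log q)$, and in between by convexity in $\sqrt x$.

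Suppose finally that $R(x)\le x/(q+x)$ for some $0<x\le3\log q$. Then $\E\partial_1^2Y_1\ge1-3\E p_2\ge1/2$. Keeping the first Wiener chaos of $Y_1$ and one term of the second,
\[
\frac{(q-1)x}{q+x}\ge\E Y_1^2\ge x\,(1-R(x))^2\,\frac{q-1}q+\frac{x^2}8\ge\frac{(q-1)qx}{(q+x)^2}+\frac{x^2}8 .
\]
This gives $1/8\le1/q$, a contradiction. So $x_q\ge(1-\epsilon)q^2/(2\log q)$. \qed

\subsection{Stability of the covariance}

Condition \eqref{eq:cond} mentions only the signal and the isotropic part of the noise. The next lemma shows that it also prevents the labels from merging or becoming unbalanced. Let
\[
\cJ\Sigma=\lambda\,\E\big[\cL_{0,\Sigma}(YY^*)(\sqrt sZ)\big],
\]
an operator on the symmetric matrices with zero row sums.

\begin{lemma}\label{lm:J}
Under \eqref{eq:cond}, all eigenvalues of $\cJ$ are real and less than $1$.
\end{lemma}
\begin{proof}
Under permutations of the labels, the space splits into three inequivalent irreducible parts: the multiples of $P$, the matrices $P\diag(v)P$ with $v\in\R^q_0$, and the matrices with zero diagonal. The operator $\cJ$ commutes with permutations, so it acts on these parts as real scalars $j_1,j_2,j_3$. Here $j_1=\lambda qR'(s)<1$. By \eqref{eq:L},
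\begin{equation}\label{eq:form}
\tr(\Sigma\,\cJ\Sigma)=\lambda q^2\,\E\Big[\sum_{a,b}\psi_a\psi_b\Sigma_{ab}^2-4\sum_a\psi_a(\Sigma\psi)_a^2+3(\psi^*\Sigma\psi)^2\Big].
\end{equation}
By Jensen's inequality, the last two terms have a non-positive sum. As $\E\psi_1\psi_2=\kappa/q^2$, we get $j_3\le\lambda\kappa<1$.

Now let $\Sigma=P\diag(v)P$ with $v\in\R^q$. Then $\tr\Sigma^2=(1-2/q)|v|^2+(\sum_av_a)^2/q^2$, and \eqref{eq:form} equals $\lambda q^2\sum_{a,b}v_av_b\Gamma_{ab}$, where
\[
\Gamma_{ab}=\E\big[\Psi_{ab}^2-2(\psi_a-\tfrac1q)(\psi_b-\tfrac1q)\Psi_{ab}\big],\qquad\Psi=\diag\psi-\psi\psi^* .
\]
Comparing $v=\mathbf 1$ with $v\in\R^q_0$ gives
\[
(q-1)j_1=(q-2)j_2+\lambda q^4\Gamma_{12}.
\]
Put $r_a=\psi_a(1-\psi_a)$ and $r=\sum_ar_a\le1-1/q$. Average $\Gamma_{12}$ over pairs of labels, and use \eqref{eq:Rprime} and $\kappa=\frac q{q-1}\E r$. This yields
\[
q^4\Gamma_{12}-\frac{2j_1}\lambda+\kappa=\frac{3q}{q-1}\,\E\Big[q(q-2)\sum_{a\ne b}\psi_a^2\psi_b^2-2q\sum_ar_a^2+r\Big].
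\]
The array $(\psi_a\psi_b)_{a\ne b}$ has row sums $r_a$. Projecting it orthogonally on the arrays $(x_a+x_b)_{a\ne b}$ gives de Caen's inequality \cite{dC}:
\[
\sum_{a\ne b}\psi_a^2\psi_b^2\ge\frac2{q-2}\sum_ar_a^2-\frac{r^2}{(q-1)(q-2)} .
\]
So the bracket above is at least $r-qr^2/(q-1)\ge0$. Consequently $(q-2)j_2\le(q-3)j_1+\lambda\kappa<q-2$.
\end{proof}

\subsection{Decorrelation}

For $0\preceq B\preceq sP$ and an independent copy $Z'$ of $Z$, let
\[
\Phi(B)=\lambda\Var\Big(\E\big[Y\big(B^{1/2}Z+(sP-B)^{1/2}Z'\big)\,\big|\,Z\big]\Big).
\]

\begin{lemma}\label{lm:Phi}
We have $\Phi(B)\le(\lambda\kappa^2+\|B\|/s)\tr B$. Moreover $\Phi(B)<\tr B$ unless $B\in\{0,sP\}$.
\end{lemma}
\begin{proof}
Work on $\R^q_0$ and put $\hat B=B/s$. Let $f_j$, $j\ge1$, be the chaos kernels of $\sqrt\lambda\,Y(\sqrt sZ)$, normalised so that $\sum_j\|f_j\|^2=\lambda\E|Y|^2=(q-1)s$. Then $\|f_1\|^2=\lambda\kappa^2(q-1)s$ and $\Phi(B)=\sum_j\langle f_j,\hat B^{\otimes j}f_j\rangle$. By permutation symmetry and Schur's lemma,
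\[
\langle f_j,(\hat B\otimes I\otimes\dots\otimes I)f_j\rangle=\|f_j\|^2\,\frac{\tr\hat B}{q-1}.
\]
This gives the first bound, and also $\Phi(B)\le\tr B$.

Equality requires $\hat Bf_2^a(I-\hat B)=0$ for each coordinate $f^a_2$ of $f_2$. Let $e_a$ be the projections on $\R^q_0$ of the coordinate vectors. By symmetry, $f_2^a$ is a multiple of the invertible matrix $e_ae_a^*-I/q$. The multiple is non-zero because $\partial_2\partial_3\psi_1>0$. Now $f_2^a$ maps the range of $I-\hat B$ into the kernel of $\hat B$, which is contained in that range. So the range is invariant under every $e_ae_a^*$. The $e_a$ span the space and no two are orthogonal, so the range is zero or everything. In the first case $B=sP$. In the second $\hat Bf_2^a=0$, so $B=0$.
\end{proof}

\section{Linearisation around the plateau}\label{sec:lin}

Let $\rho$ be a family of laws, $\rho^*\in\cP$ and $\rho^\tau=(1-\tau)\rho^*+\tau\rho$. For a set $F$ of edges entering a vertex, let $h^\tau_F=\sum_{f\in F}u(y_f)-H(\rho^\tau)$, with independent $y_f\sim\rho^\tau_f$. For an arbitrary family $\delta$, set
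\[
D^\tau_F[\delta](g)=\sum_{f\in F}\delta_f\big(y\mapsto\E g(h^\tau_{F\setminus f}+u(y))\big)-H(\delta)\cdot\E\nabla g(h^\tau_F),
\]
and define the linear operator $\cD$ by
\[
(\cD\delta)_e(\varphi)=\int_0^1D^\tau_{F(e)}[\delta](\varphi\circ Y)\,d\tau .
\]
Then $\cT(\rho)-\cT(\rho^*)=\cD(\rho-\rho^*)$. So the difference of two flows solves, exactly,
\begin{equation}\label{eq:diff}
\dot\delta=(\cD(t)-1)\delta .
\end{equation}
We call the sum over $f$ the \emph{local part} of $\cD$, and the last term its \emph{field part}.

\begin{lemma}\label{lm:taylor}
Let $v\in V_0$, $\|\varphi\|_{C^4}\le1$ and $g=\varphi\circ Y$. Put $\alpha_f=|m(\rho_f)|+|\theta|$, $\alpha_v^2=\theta^2\sum_{f\to v}\alpha_f^2$ and $h^\tau_v=h^\tau_{F(v)}$. Then
\begin{align*}
(\cD\delta)_v(\varphi)&=\int_0^1\E\cL_{b_v,\Sigma_v}g(h_v^\tau)\,d\tau+O(\alpha_vN_v(\delta)),\\
\big((\cD\delta)_v-(\cD\delta)_{vw}\big)(\varphi)&=\theta\,m(\delta_{wv})\cdot\!\int_0^1\!\E\nabla g(h_v^\tau)\,d\tau+O\big(\theta^2|\delta_{wv}|+|\theta|(\alpha_{wv}+\alpha_v)N_v(\delta)\big).
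\end{align*}
In particular, the rows of $\cD$ with tail in $V_0$ form an operator of norm at most $K$, and their field part has norm at most $K|H(\delta)|$.
\end{lemma}
\begin{proof}
Let $e$ have tail $v$ and put $F=F(e)$. For any $g\in C^4$, expand $y\mapsto\E g(h_{F\setminus f}^\tau+u(y))$ to second order, using $u(y)_a=\theta y_a-\theta^2y_a^2/2+O(\theta^3)$. The remainder has $C^4$ norm at most $K|\theta|^3(\|g\|_{C^3}+|\theta|\|g\|_{C^4})$. Replacing $h^\tau_{F\setminus f}$ by $h^\tau_F$ changes $\E\nabla g$ by $O(\theta\alpha_f)\|g\|_{C^3}$, and $\E\nabla^2g$ by $O(\theta)\|g\|_{C^3}$. Summing over $f$ and using Cauchy--Schwarz,
\begin{equation}\label{eq:tay}
\big|D^\tau_F[\delta](g)-\E\cL_{b_e,\Sigma_e}g(h^\tau_F)\big|\le K\big(\|g\|_{C^3}+|\theta|\|g\|_{C^4}\big)\alpha_vN_v(\delta).
\end{equation}
This gives the first formula.

For the second, let $F'=F(vw)$ and $\tilde g=\E g(\cdot+u(y_{wv}))-g$. Then
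\[
D^\tau_{F(v)}[\delta](g)-D^\tau_{F'}[\delta](g)=\delta_{wv}\big(y\mapsto\E g(h^\tau_{F'}+u(y))\big)+D^\tau_{F'}[\delta](\tilde g).
\]
The first term is $\theta\,m(\delta_{wv})\cdot\E\nabla g(h^\tau_v)+O(\theta^2|\delta_{wv}|)$. For the other one, apply \eqref{eq:tay} with $\|\tilde g\|_{C^2}\le K|\theta|\alpha_{wv}$, $\|\tilde g\|_{C^3}\le K|\theta|$, $\|\tilde g\|_{C^4}\le K$ and $|b_{vw}|+|\Sigma_{vw}|\le KN_v(\delta)$. The norm bounds follow by summing squares, using $\alpha_v\le K$ and \eqref{eq:N}.
\end{proof}

Let $\cD_U$ be the compression of $\cD$ to the slots with tail in $U$.

\begin{lemma}\label{lm:linstab}
Let $U\subset V_0$ with $|V\setminus U|\le d^{-\gamma}n$. Assume that each $v\in U$ has at most $2\eta_0d$ neighbours outside $U$, and is regular throughout a time interval. On that interval, the propagator of $\cD_U(\cdot)-1$ over a time $t$ has norm at most $Ke^{-ct}$.
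\end{lemma}
\begin{proof}
For $\delta$ supported on tails in $U$, and $v\in U$, put
\[
m_v=m(\delta_v),\qquad p_v=\theta\sum_{w\in U,\,w\sim v}m(\delta_w-\delta_{wv}),\qquad\bar C=\frac1n\sum_{v\in U}C(\delta_v).
\]
Then $b_v=(W_Um-p)_v$. Since $\theta^2A=\frac\lambda n\mathbf 1\mathbf 1^*+\theta W$, the root mean square of $\Sigma_v-\lambda\bar C$ over $U$ is $O(\theta)\|\delta\|$.

Let $\Lambda(b,\Sigma)$ be the functional $\varphi\mapsto\E\cL_{b,\Sigma}(\varphi\circ Y)(\sqrt sZ)$. At a regular vertex $\alpha_v=o(1)$. So Lemma \ref{lm:taylor} and \eqref{eq:clt} show that $\cD_U(t)=\cD_0+o(1)$ in operator norm, where
\[
(\cD_0\delta)_v=\Lambda(b_v,\lambda\bar C),\qquad(\cD_0\delta)_v-(\cD_0\delta)_{vw}=\theta\,1_{w\in U}\,\Lambda(m_w,0).
\]
Exponential decay persists under small perturbations of the generator. It is therefore enough to treat $\dot\delta=(\cD_0-1)\delta$. As $\cD_0\delta$ is a bounded linear function of $(m,p,\bar C)$, we only need these variables to decay.

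We have $m(\Lambda(b,0))=\kappa b$, and all degrees within $U$ are $(1+o(1))d$. Up to another $o(1)$ perturbation, the variables solve
\begin{align*}
\dot m&=-m+\kappa(W_Um-p)+\mathbf 1\otimes\mathcal B_1\bar C,\\
\dot p&=-p+\lambda\kappa\,m,\\
\dot{\bar C}&=(\cJ-1)\bar C+\mathcal B_2\bar b,\qquad\bar b=\tfrac1n\langle\mathbf 1,W_Um-p\rangle,
\end{align*}
where $\mathcal B_1,\mathcal B_2$ are fixed linear maps.

First ignore $\mathcal B_1$. On the eigenspace of $W_U$ with eigenvalue $\mu$, the pair $(m,p)$ evolves by a $2\times2$ matrix with trace $\kappa\mu-2$ and determinant $1-\kappa\mu+\lambda\kappa^2$. At $\mu=\lambda+1$, the trace is negative and the determinant equals $(1-\kappa)(1-\lambda\kappa)>0$. Both inequalities improve as $\mu$ decreases. By Lemma \ref{lm:spec}, this evolution has norm at most $Ke^{-ct}$.

Consequently $\bar b(t)$ is the sum of a term bounded by $Ke^{-ct}\|\delta(0)\|$ and of $\int_0^t\omega(t-t')\mathcal B_1\bar C(t')\,dt'$. Here $\omega(t)$ is the value of $\bar b$ for the initial condition $(m,p)=(\mathbf 1,0)$, so $|\omega(t)|\le Ke^{-ct}$. The $j$-th iterate of $(m,p)\mapsto(W_Um-p,\lambda m)$ sends $(\mathbf 1,0)$ to $(Q_j(W_U)\mathbf 1,\lambda Q_{j-1}(W_U)\mathbf 1)$. Therefore
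\[
\omega(t)=e^{-t}\sum_{j\ge0}\frac{(\kappa t)^j}{j!}\,\frac1n\langle\mathbf 1,Q_{j+1}(W_U)\mathbf 1\rangle .
\]
By Lemma \ref{lm:spec} this is $o(1)$ on bounded intervals, and so $\int_0^\infty e^{ct/2}|\omega(t)|\,dt=o(1)$. By Lemma \ref{lm:J}, $\|e^{t(\cJ-1)}\|\le e^{-ct}$. Duhamel's formula now gives exponential decay of $\bar C$, and then of $(m,p)$.
\end{proof}

\section{Proof of Proposition \ref{pr:stab}}\label{sec:stab}

Lemma \ref{lm:linstab} leaves out two kinds of vertices. Those outside the core may amplify a perturbation. We handle them with a weight that follows non-backtracking paths, a one-sided analogue of the weights of Combes and Thomas \cite{CT}. Those at which the perturbation is large are handled by counting.

\subsection{A weighted norm}

Give $v$ the cost $c(v)=0$ if $v\in V_0$, and $c(v)=\lceil2\log_2(d(\deg v+1))\rceil$ otherwise. The \emph{level} of a slot $e$ is
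\[
\ell(e)=\max\Big(\sum_{i=0}^rc(v_i)-\frac rk\Big).
\]
The maximum is over the self-avoiding paths $v_0,\dots,v_r$ that end at the tail of $e$ and have $r=0$ or $v_{r-1}v_r\to e$. All slots with tail $v$ have level $\ell(v)$, except possibly one edge, whose level is smaller. Let $e_v$ be a slot of least level with tail $v$. The next lemma is proved in Appendix \ref{app:graph}.

\begin{lemma}\label{lm:level}
With high probability, $\frac1n\sum_v16^{\ell(v)}1_{\ell(v)>0}=\negl$, and there is a set $X$ of $o_n(1)\,n$ vertices such that
\begin{equation}\label{eq:lev}
\ell(f)\le\ell(e)-c(v)+1/k\qquad\text{whenever $f\to e$ and $e$ has tail }v\notin X .
\end{equation}
\end{lemma}

Let $\delta^{\le j}$ be the restriction of $\delta$ to the slots of level at most $j$, and $\delta^{>j}=\delta-\delta^{\le j}$. At each vertex, the restriction keeps either all slots or at most one. So $\|\delta^{\le j}\|\le\sqrt2\|\delta\|$. Define
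\[
\|\delta\|_*=\max_{j=0,1,2,\dots}2^{-j}\|\delta^{\le j}\| .
\]
Splitting the vertices according to $\lceil\ell(v)\rceil$ and using Cauchy--Schwarz and Lemma \ref{lm:level},
\begin{equation}\label{eq:field}
\frac1n\sum_{v:\,\ell(v)>0}|\delta_v|=\negl\|\delta\|_*,\qquad|H(\delta)|\le K\sqrt d\,\|\delta\|_* .
\end{equation}

\begin{lemma}\label{lm:weighted}
Let $S\supset X$, and let $\Pi$ be the restriction to the slots with tail outside $S$. Then $\|\Pi\cD\|_*\le K$. If $U=V_0\setminus S$ satisfies the assumptions of Lemma \ref{lm:linstab}, then the propagator of $\Pi\cD\Pi-1$ over a time $t$ has $\|\cdot\|_*$-norm at most $Ke^{-ct}$. The constants do not depend on $k$, provided $k$ is large.
\end{lemma}
\begin{proof}
By \eqref{eq:lev}, $(\Pi\cD\delta)^{\le j}$ depends only on $\delta^{\le j+1}$ and on $H(\delta^{>j+1})$. The latter is $\negl\|\delta\|_*$ by \eqref{eq:field}. So Lemma \ref{lm:taylor} bounds the rows with tail in the core by $K$.

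If $e$ has tail $v\notin V_0\cup S$, then $|(\cD\delta)_e|^2\le K\deg v\sum_{f\to e}|\delta_f|^2+K|H(\delta)|^2$. If also $\ell(e)\le j$, these edges $f$ have level at most $j+1-c(v)$. We sum over $e$, grouping the vertices by their cost $i$. Using $(\deg v+1)^2\le2^{c(v)}d^{-2}$ and $\frac1n\sum_f|\delta_f|^2\le Kd\|\delta\|^2$, we obtain the bound
\[
\sum_{i\le j+1}K2^id^{-1}\|\delta^{\le j+1-i}\|^2+\negl|H(\delta)|^2\le Kd^{-1}4^j\|\delta\|_*^2 .
\]
So the rows outside the core have norm $O(d^{-1/2})$. Up to this small perturbation, $\Pi\cD\Pi$ is block triangular with diagonal blocks $\cD_U$ and $0$. It remains to bound the propagator $\mathcal U_t$ of $\cD_U-1$.

By Lemma \ref{lm:linstab}, $\|(\mathcal U_t\delta^{\le j+1})^{\le j}\|\le Ke^{-ct}2^j\|\delta\|_*$. Expand $\mathcal U_t\delta^{>j+1}$ in its Dyson series in $\cD_U$. By \eqref{eq:lev}, up to $k$ applications of the local part keep the support at levels above $j$. On such families the field part is $\negl$, by \eqref{eq:field}. Hence, for bounded $t$,
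\[
\|\mathcal U_t\|_*\le Ke^{-ct}+K\sum_{i>k}\frac{(Kt)^i}{i!}+\negl .
\]
Fix $t_*$ such that the first term is at most $1/4$. For large $k$ and $d$ the right side is then at most $1/2$ at $t=t_*$, and at most $K$ for $t\le t_*$. Iterating gives the claim.
\end{proof}

\subsection{Counting the large vertices}

Let $\delta=\rho-\rho^*$. We show that
\begin{equation}\label{eq:half}
\|\delta(0)\|_*\le2d^{-\gamma}\quad\Longrightarrow\quad\|\delta(3L)\|_*\le\tfrac12\|\delta(0)\|_*+o_n(1).
\end{equation}
In this subsection $K$ may depend on $\eta$, but not on $M,L,k$. We omit additive terms $o_n(1)$, which come from the set $X$.

For a set $S$ of vertices put
\[
S^{\le j}=\{v\in S:\ell(e_v)\le j\},\qquad|S|_*=\max_j4^{-j}|S^{\le j}|/n .
\]
If $v\in V_0\setminus X$ and $\ell(e_v)\le j$, then every family $\chi$ satisfies $N_{e_v}(\chi)\le KN_v(\chi^{\le j+1})+\negl\|\chi\|_*$. So \eqref{eq:N}, Minkowski's inequality and Markov's inequality give, for an interval $I=[t_1,t_2]$ and $\beta>0$,
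\begin{equation}\label{eq:markov}
\Big|\Big\{v\in V_0\setminus X:\ \sup_{t\in I}N_{e_v}(\chi(t))>\beta\Big\}\Big|_*\le\frac K{\beta^2}\Big(\|\chi(t_1)\|_*+\int_I\|\dot\chi\|_*\,dt\Big)^2 .
\end{equation}

For $i=0,1,2$ let $I_i=[iL,3L]$. Call $v\in V_0$ \emph{large on} $I_i$ if $N_{e_v}(\delta(t))>\eta$ for some $t\in I_i$. Otherwise $v$ is regular throughout $I_i$, since one edge changes $N_v(\delta)$ by $O(\theta)$. Let $S_i$ be obtained from $X$ and the vertices that are large on $I_i$ by taking the closure, adding core vertices only.

By Gronwall's inequality, $\|\delta(t)\|_*\le e^{KL}\|\delta(0)\|_*$ on $I_0$. By \eqref{eq:markov} at level $0$ and Lemma \ref{lm:level}, there are at most $(Ke^{KL}d^{-2\gamma}+\negl)n$ large vertices. Hence Lemmas \ref{lm:sparse} and \ref{lm:weighted} apply to $S_i$ on $I_i$.

A vertex of $S_i^{\le j}$ added by the closure has at least $\eta_0d-1$ earlier neighbours in $S_i^{\le j+1}$, by \eqref{eq:lev}. By Lemma \ref{lm:sparse}(i) there are at most $2|S_i^{\le j+1}|/(\eta_0d-1)$ such vertices. So the closure at most doubles $|\cdot|_*$. Put
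\[
a_i=\|\delta(iL)\|_*^2,\qquad x_i=|S_i|_* .
\]

Fix $i$, let $\Pi$ correspond to $S_i$, and put $\xi=(1-\Pi)\delta$. Both flows are coherent, so each core vertex contributes at most $K/n$ to $\|\xi^{\le j}\|^2$. Hence $\|\xi(t)\|_*^2\le Kx_i$. By \eqref{eq:diff}, $\Pi\delta$ solves the equation with generator $\Pi\cD\Pi-1$ and source $\Pi\cD\xi$. Lemma \ref{lm:weighted} gives
\begin{equation}\label{eq:rec1}
a_{i+1}\le K(e^{-cL}a_i+x_i).
\end{equation}

To bound the $x_i$, write, on $I_i$,
\[
\delta=\delta^{\rm old}+\sum_{j\ge0}\mathcal K^j\xi,\qquad(\mathcal K\xi)(t)=\int_{iL}^te^{-(t-t')}\Pi\cD(t')\xi(t')\,dt' .
\]
Here $\delta^{\rm old}$ is the solution without source started from $\Pi\delta(iL)$. Its norm, and that of its derivative, are at most $Ke^{-c(t-iL)}\sqrt{a_i}$.

Let $\zeta$ be the sum of the terms with $j\le k$, with $\cD$ replaced by its local part. The terms with $j>k$ have norm at most $K\sqrt{x_i}\,(KL)^j/j!$. The terms of $\zeta$ are supported within distance $k$ of $S_i$. For large $\gamma$ this neighbourhood has at most $d^{-4}n$ vertices, by Cauchy--Schwarz. Together with \eqref{eq:field}, this shows that $|H(\cdot)|\le d^{-1}\|\cdot\|_*$ on each of these terms. So, for large $k$ and $d$,
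\[
\delta=\zeta+\chi,\qquad\chi=\delta^{\rm old}+\delta^{\rm rem},\qquad\|\delta^{\rm rem}\|_*+\|\dot\delta^{\rm rem}\|_*\le\frac{\sqrt{x_i}}{ML},\qquad|H(\zeta)|\le\frac\eta4 .
\]

Call an edge \emph{reached} if it ends a non-backtracking walk of at most $k+1$ edges whose first tail is in $S_i$ and whose other tails are not. The family $\zeta$ vanishes on all other edges. Call $v\in V_0\setminus X$ a \emph{hub} if $F(e_v)$ contains $M$ reached edges. If $\ell(e_v)\le j$, the corresponding walks start in $S_i^{\le j+2}$, by \eqref{eq:lev}. By Lemma \ref{lm:sparse}(ii), the set of hubs has $|\cdot|_*\le Kx_i/M$.

If $v\in V_0\setminus X$ is not a hub, then $\delta_f=\chi_f$ on all but at most $M$ edges of $F(e_v)$. On those edges we use $|\delta_f|\le K$ and $|\theta|\sum|\chi_f|\le\sqrt M N_{e_v}(\chi)$. This gives
\[
N_{e_v}(\delta)\le K\sqrt M\,N_{e_v}(\chi)+KM|\theta|+\eta/4 .
\]
So such a vertex is large only if $N_{e_v}(\chi)>1/(K\sqrt M)$ at some time. We apply \eqref{eq:markov} to $\chi$ on $I_0$ for $i=0$, and on $I_{i+1}$ for $i=0,1$:
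\begin{equation}\label{eq:rec2}
x_0\le KMa_0+\frac KMx_0,\qquad x_{i+1}\le KMe^{-cL}a_i+\frac KMx_i .
\end{equation}
Take $M$ large, and then $L$ with $M^3e^{-cL}\le1$. From \eqref{eq:rec1} and \eqref{eq:rec2} we get, in turn,
\[
x_0,a_1\le KMa_0,\qquad x_1,a_2\le Ka_0,\qquad x_2,a_3\le Ka_0/M .
\]
This proves \eqref{eq:half}.

Iterating \eqref{eq:half} gives $\|\delta(t)\|_*\le2^{-t/(3L)}+o_n(1)$, uniformly in $t$. By Lemma \ref{lm:level} and Cauchy--Schwarz,
\[
\|\delta^{>j}\|^2\le\frac Kn\sum_{v:\,\ell(v)>j}(\deg v+1)\le4^{-j}\negl .
\]
Hence $\|\delta(t)\|\le2^j\|\delta(t)\|_*+2^{-j}\negl$ for every $j$. Taking $j=0$ gives the first assertion of the proposition, and taking $j$ large gives the second. \qed

\section{Proof of Proposition \ref{pr:forget}}\label{sec:forget}

We work with the tree process and drop the tildes. By \eqref{eq:N}, at each time $t\in[T,T+d]$ all but $\negl n$ vertices are regular for $\bar\rho(t)$ and have all their neighbours in the core. In particular $\frac\lambda n\sum_v\Var y_v(t)=(q-1)s+o(1)$. Note that $\lambda\kappa^2<1$.

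Let $\cF$ be the history up to time $T$, and let $\cF_j(v)$ be generated by the marks at distance less than $j$ from $v$. Let $(\mathcal G_v,\mathcal G_v')$ be either $(\cF,\cF)$ or $(\cF_j(v),\cF_{j+1}(v))$. We claim that
\begin{equation}\label{eq:two}
\frac\lambda n\sum_v\Var\E[z_v(t)\,|\,\mathcal G'_v]=\Phi(B)+o(1),\qquad B=\frac\lambda n\sum_v\Cov\E[y_v(t)\,|\,\mathcal G_v].
\end{equation}
Here $B$ is within $o(1)$ of the domain of $\Phi$, and we identify it with the nearest point of that domain.

Indeed, take two copies of the messages entering $v$ that are conditionally independent given $\mathcal G'_v$. The pairs belonging to different edges are independent. At a regular vertex, the central limit theorem gives $\lambda\Var\E[z_v|\mathcal G_v']=\Phi(B_v)+o(1)$, where $B_v=\theta^2\sum_{w\sim v}\Cov\E[y_{wv}|\mathcal G_w]$. Since $\E|y_{wv}-y_w|^2\le K\theta^2+Ke^{-t}$, we may replace $y_{wv}$ by $y_w$. As $\theta^2A=\frac\lambda n\mathbf 1\mathbf 1^*+\theta W$, the root mean square of $B_v-B$ is then $o(1)$. This proves \eqref{eq:two}.

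\subsection{The messages are not frozen}

Let $\Delta^2=\frac1n\sum_v\E|y_v(T)-z_v(T)|^2$, and let $B_j$ be the matrix in \eqref{eq:two} for $\mathcal G_v=\cF_j(v)$ and $t=T$. Then $B_0=0$. By martingale convergence, $\tr B_j\to(q-1)s+o(1)$ as $j\to\infty$. By \eqref{eq:two},
\[
\sqrt{\tr B_{j+1}}\le\sqrt{\Phi(B_j)}+\sqrt\lambda\,\Delta+o(1).
\]
By Lemma \ref{lm:Phi} there are $\varrho<1$ and $0<\beta_0<(q-1)s/2$ such that $\Phi(B)\le\varrho^2\tr B$ when $\tr B\le\beta_0$. If $\sqrt\lambda\,\Delta+o(1)\le(1-\varrho)\sqrt{\beta_0}$, then $\tr B_j\le\beta_0$ for all $j$, a contradiction. So $\Delta\ge c$, which is (i).

\subsection{The conditional means become small}

Let $B(t)$ be the matrix in \eqref{eq:two} for $\mathcal G_v=\cF$, and let $\tau$ be a small constant. Each message changes during $[T,T+\tau]$ with probability at most $\tau$. Hence $\E|z_v(t)-z_v(T)|^2\le K\tau+o(1)$ on this interval, if $v$ is regular at both times.

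Condition on $\cF$ and on whether the clock of $v$ rings in $[T,T+\tau]$. If it does not, then $y_v(T+\tau)=y_v(T)$. If it does, the mean of $y_v(T+\tau)$ is an average of the $\E[z_v(t)|\cF]$. Therefore
\[
\frac1n\sum_v\E\Var\big(y_v(T+\tau)\,\big|\,\cF\big)\ge e^{-\tau}(1-e^{-\tau})\big(\Delta-K\sqrt\tau-o(1)\big)^2 .
\]
So $\tr B(T+\tau)\le(q-1)s-c$.

For $t\ge T$, the conditional laws solve \eqref{eq:flow} on the cover, with the field $H(\bar\rho(t))$. By \eqref{eq:two} and the triangle inequality, the upper right derivative satisfies
\[
\frac{d}{dt}\sqrt{\tr B}\le-\sqrt{\tr B}+\sqrt{\Phi(B)}+o(1).
\]
Fix a constant $\beta>0$. By Lemma \ref{lm:Phi} and compactness, the right side is below a negative constant when $\beta\le\tr B\le(q-1)s-c$, provided $\eta$ is small. Hence $\tr B(t)\le\beta$ after a time that does not depend on $d$.

\subsection{Exponential contraction}

Let $a_v$ be the maximum of $\sd m(\rho_e)$ over the slots $e$ with tail $v$. Let $r_v$ be the supremum of $\sd\rho_e(\varphi)$ over these slots and over $\|\varphi\|_{C^4}\le1$. Both are bounded by $K$. Put
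\[
\hat a_v^2=\theta^2\sum_{w\sim v}a_w^2,\qquad\hat r_v^2=\theta^2\sum_{w\sim v}r_w^2,\qquad\|a\|^2=\frac1n\sum_{v\in V_0}a_v^2,
\]
and define $\|r\|$ likewise.

The laws $\rho_f$, $f\to e$, are independent. For $g=\varphi\circ Y$ we have
\[
\cT_e(\varphi)=\text{const}+\theta\,\E[\nabla g(h_e-u(y_f))\,|\,\cF]\cdot m(\rho_f)+\rho_f(\tilde\varphi),\qquad\|\tilde\varphi\|_{C^4}\le K\theta^2,
\]
where the constant, the gradient and $\tilde\varphi$ are independent of $\rho_f$. The Efron--Stein inequality gives
\begin{equation}\label{eq:es1}
\sd\cT_e(\varphi)\le K\hat a_v+K|\theta|\hat r_v .
\end{equation}
At a regular vertex, $\E[\nabla Y(h_e-u(y_f))|\cF]$ has mean $\kappa P+o(1)$. By the argument for \eqref{eq:es1}, its standard deviation is at most $K(\hat a_v+|\theta|)$. Fix $\kappa'>\kappa$ with $\lambda\kappa'^2<1$. There is then a constant $\beta_1>0$ such that
\begin{equation}\label{eq:es2}
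\sd m(\cT_e)\le\kappa'\hat a_v+K|\theta|\hat r_v\qquad\text{if $v$ is regular and }\hat a_v^2\le\beta_1 .
\end{equation}

At a core vertex whose neighbours are all in the core, $\hat a_v^2=\lambda\|a\|^2+\theta(W_{V_0}a^2)_v$. So if $\lambda\|a\|^2\le\beta_1/2$, the fraction of vertices with $\hat a_v^2>\beta_1$ is at most $K\theta^2\|a\|^2+\negl$. Also $\|\hat a\|^2\le\lambda(1+\eta_0)\|a\|^2+\negl$, and similarly for $\hat r$. Thus, as long as $\lambda\|a\|^2\le\beta_1/2$, \eqref{eq:es1} and \eqref{eq:es2} give
\[
\frac d{dt}\|a\|\le-c\|a\|+K|\theta|\,\|r\|+\negl,\qquad\frac d{dt}\|r\|\le-\tfrac12\|r\|+K\|a\|+\negl .
\]
We have $\lambda\|a\|^2\le2\tr B+K\theta^2$. By the previous subsection, $\lambda\|a\|^2\le\beta_1/4$ after a bounded time, and the first inequality preserves this bound. The two inequalities then give $\|r\|=\negl$ at time $T+d$.

It remains to pass from single test functions to the dual norm. A function with $\|\varphi\|_{C^4}\le1$ is uniformly within $K/N$ of a trigonometric polynomial of degree $N$ with bounded coefficients, in a fixed basis. Hence, for every $N\ge1$,
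\[
\big(\E|\rho_e-\bar\rho_e|^2\big)^{1/2}\le K/N+KN^{q+4}r_v .
\]
Taking for $N$ an arbitrarily large power of $d$ proves (ii). \qed

\appendix
\section{Proofs of the graph estimates}\label{app:graph}

We condition on labels whose classes have sizes $n/q+O(n^{2/3})$.

\begin{proof}[Proof of Lemma \ref{lm:sparse}]
Let $\epsilon=1/(8(k+1))$. The probability that some $N$ vertices span at least $(1+\epsilon)N$ edges is at most $(Kd^{1+\epsilon}(N/n)^\epsilon)^N$. Summing over $N$ shows that, for large $\gamma$, with high probability this happens for no $1\le N\le d^{1-\gamma}n$. This gives (i).

If (ii) fails, choose $N'=\lceil4|S|/M\rceil$ of the vertices in question, and take the union of their $MN'$ walks. In this union the chosen vertices have degree at least $M$, the other vertices of $S$ at least $1$, and all remaining vertices at least $2$. So the number of edges exceeds the number of vertices by at least $((M-2)N'-|S|)/2\ge MN'/4$. There are at most $2(k+1)MN'$ vertices, a contradiction.
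\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:spec}]
Let $o_1,\dots,o_{q-1}$ be an orthonormal basis of $\R^q_0$. Put $\chi_i(v)=\sqrt{q/n}\,o_i(\sigma_v)$ and $\chi_0=\mathbf 1/\sqrt n$. With $W^0=\theta(A-\E A)$,
\[
W=W^0+\lambda\sum_{i\ge1}\chi_i\chi_i^*+o_n(1).
\]

We use two results of \cite{BBK}, for the matrix $\mathsf H=(A-\E A)/\sqrt{d'}$, where $d'=d+o_n(1)$ is the largest expected degree. Let $\mathsf B$ be the non-backtracking matrix weighted by $\mathsf H$. First, there are universal $C,c$ such that the spectral radius of $\mathsf B$ is at least $1+\epsilon$ with probability at most $Cn^{3-c\sqrt{d'}\log(1+\epsilon)}$. Second, $z\ge1$ is an eigenvalue of $\mathsf B$ if and only if the matrix with entries
\[
1_{v=w}\Big(1+\sum_x\frac{\mathsf H_{vx}^2}{z^2-\mathsf H_{vx}^2}\Big)-\frac{z\mathsf H_{vw}}{z^2-\mathsf H_{vw}^2}
\]
is singular. This matrix tends to the identity as $z\to\infty$. So for large $d$ it is, with high probability, positive semi-definite at $z=1+\epsilon$. Restrict it to $V_0$, where $\sum_x\mathsf H_{vx}^2\le1+2\eta_0$, and argue in the same way for $-\mathsf H$. It follows that $\|W^0_U\|$ is at most $2\sqrt\lambda$ plus an arbitrarily small constant.

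Let $\mu$ be the semicircle law of variance $\lambda$. Expand $\langle\chi_i,(W^0)^j\chi_{i'}\rangle$ as a sum over walks. Its variance tends to zero. Only walks that cover a tree, using each edge at least twice, contribute to its limiting mean. A tree with $r$ edges has weight $O(d^{r-j/2})$. The walks with $r=j/2$ are closed and are counted by the Catalan numbers. Thus
\[
\langle\chi_i,(W^0)^j\chi_{i'}\rangle=1_{i=i'}\int x^jd\mu+O_j(d^{-1/2}).
\]
The entries of $W^0$ are dominated by those of $\mathsf N=|\theta|(A+\frac{2d}n\mathbf 1\mathbf 1^*)$, and $\frac1n\sum_v(\mathsf N^i\mathbf 1)_v^4=O_i(d^{2i})$. By H\"older's inequality, the walks that leave $U$ contribute $O_j(d^{j/2})(|V\setminus U|/n)^{1/2}$. So the same moment formula holds for $W^0_U$ when $\gamma$ is large.

We have $\lambda+1>2\sqrt\lambda$ and $\int(\lambda+1-x)^{-1}d\mu=1/\lambda$. Approximating the resolvent by polynomials, the matrix $\big(\lambda\langle\chi_i,(\lambda+1+\epsilon-W^0_U)^{-1}\chi_{i'}\rangle\big)_{i,i'\ge1}$ therefore has norm less than $1$. This gives the upper bound on $W_U$. Finally, when $\langle\chi_0,W_U^j\chi_0\rangle$ is expanded, every term involving some $\chi_i$ with $i\ge1$ is small. So this quantity is close to $\int x^jd\mu$, and $\int Q_j\,d\mu=0$ for $j\ge1$.
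\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:level}]
Let the \emph{defect} of $v$ be $\lfloor|\deg v-d|/(\eta_0d)\rfloor$. By Lemma \ref{lm:sparse}(i), in each connected component of $V\setminus V_0$ at least half the vertices have positive defect.

Take a path with positive value in the definition of the level, and add to it the components of $V\setminus V_0$ that it meets. Let $D\ge1$ be the total defect of the resulting connected set. The total cost of the path is at most $KD\log d$. So its value is at most $KD\log d$, and the set has at most $N_D=KkD\log d$ vertices.

Let $Z_D$ be the fraction of vertices lying in a connected set with at most $N_D$ vertices and total defect at least $D$. The expected number of trees with $N$ vertices containing a given vertex is at most $(Kd)^N$. Given such a tree and a choice of signs, $\sum\pm(\deg v-d)$ over its vertices is a sum of independent bounded terms, with mean $O(N)$ and variance $O(Nd)$. By Bernstein's inequality,
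\[
\E Z_D\le(Kd)^{N_D}\exp\Big(-\frac{c\,\eta_0^2\,dD}{k\log d}\Big)\le e^{-D\sqrt d}.
\]
Each $Z_D$ converges in probability to a constant, by local convergence. Markov's inequality controls the sum over large $D$. So with high probability $\sum_Dd^{KD}Z_D=\negl$, which is the first claim.

Inequality \eqref{eq:lev} is trivial if $\ell(f)=0$. Otherwise it follows by extending an optimal path for $f$ to $v$, unless that path already contains $v$. Let $X$ be the set of vertices $v$ for which this happens for some $f$. Given $D_0$, such a vertex is either counted by some $Z_D$ with $D>D_0$, or lies on a cycle of length at most $N_{D_0}$. Hence $|X|/n\to0$ in probability.
\end{proof}

\section{Proof of Lemma \ref{lm:lln}}\label{app:lln}

Let $y^\circ$ be BP on $G$ with the same clocks and initial values as $y$, but with the deterministic field $H^\circ(t)=H(\rho(t))$. A \emph{chain} of length $i$ from $v$ is a sequence of rings $(v_0,t_0),\dots,(v_i,t_i)$ such that $v=v_0,\dots,v_i$ is a non-backtracking walk and $T\ge t_0>\dots>t_i$. For fixed $i$ and large $n$, the expected number of such chains, averaged over $v$, is at most $2d^iT^{i+1}/(i+1)!$. If there is no chain of length $r'$ from $v$, then the values of $y^\circ$ at $v$ depend only on the ball of radius $r'$. The update is $K$-Lipschitz in each argument. So, for a slot $e$ with tail $v$,
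\begin{equation}\label{eq:chain}
|y_e(t)-y^\circ_e(t)|\le\sum_{\text{chains from }v,\ t_0\le t}K^{i+1}\,|H(t_i-)-H^\circ(t_i)| .
\end{equation}
The same bound compares any two prescribed fields.

Call $v$ \emph{tame} if its ball of radius $r'$ is a tree with degrees at most $D$, no clock in this ball rings more than $D$ times before $T$, and no chain of length $r'$ starts at $v$. Given $\epsilon'>0$, choose $r'$ and $D$ so that the expected fraction of vertices that are not tame is at most $\epsilon'$.

Consider an average over $v$ of bounded functions of the marks in balls of bounded radius and degree. It has bounded differences $O(1/n)$, so it concentrates with failure probability $e^{-cn}$. At a tame vertex, $y^\circ$ agrees with the tree process. Hence the assertions of the lemma hold for $y^\circ$ at any fixed time, with an error that tends to zero with $\epsilon'$. In particular $|\frac{d\theta}n\sum_vy^\circ_v-H^\circ|\le K'\epsilon'$, where $K'$ denotes constants depending only on $q,\lambda,d,T$. These bounds extend to all $t\le T$ by using a fine grid of times, since only a small fraction of the clocks ring between two consecutive grid points.

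For an interval $J$, let $\mu(J)$ be $1/n$ times the sum of $K^{i+1}$ over the chains from tame vertices with $t_i\in J$. Then $\E\mu(J)\le K'|J|$, with $K'$ independent of $r'$ and $D$. Divide $[0,T]$ into intervals of length $h$. By bounded differences, with probability $1-e^{-cn}$ all of them satisfy $\mu(J)\le2K'h$. Put $E_j=\sup_{t\le jh}|H(t)-H^\circ(t)|$. By \eqref{eq:chain},
\[
E_j\le K'\epsilon'+K'h\sum_{i\le j}E_i .
\]
For small $h$, the discrete Gronwall inequality gives $E_j\le K'\epsilon'$ for all $j$. By \eqref{eq:chain} again, $y$ and $y^\circ$ differ by at most $K'\epsilon'$ on average over the vertices. As $\epsilon'$ is arbitrary, the lemma follows. No constant depends on the starting configuration or on the functions $F_v$. \qed

\begin{thebibliography}{99}
\bibitem{Abbe} E.~Abbe. Community detection and stochastic block models. arXiv:1703.10146; \emph{J. Mach. Learn. Res.} 18, 2018.
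\bibitem{AS} E.~Abbe and C.~Sandon. Proof of the achievability conjectures for the general stochastic block model. \emph{Comm. Pure Appl. Math.} 71, 2018.
\bibitem{AK} N.~Alon and N.~Kahale. A spectral technique for coloring random 3-colorable graphs. \emph{SIAM J. Comput.} 26, 1997.
\bibitem{ART} M.~C.~Angelini and F.~Ricci-Tersenghi. Limits and performances of algorithms based on simulated annealing in solving sparse hard inference problems. arXiv:2206.04760.
\bibitem{BBK} F.~Benaych-Georges, C.~Bordenave and A.~Knowles. Spectral radii of sparse random matrices. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 56, 2020. arXiv:1704.02945.
\bibitem{BLM} C.~Bordenave, M.~Lelarge and L.~Massouli\'e. Nonbacktracking spectrum of random graphs: community detection and nonregular Ramanujan graphs. \emph{Ann. Probab.} 46, 2018.
\bibitem{dC} D.~de Caen. An upper bound on the sum of squares of degrees in a graph. \emph{Discrete Math.} 185, 1998.
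\bibitem{CKZ} F.~Caltagirone, F.~Krzakala and L.~Zdeborov\'a. On convergence of approximate message passing. arXiv:1401.6384.
\bibitem{CT} J.-M.~Combes and L.~Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. \emph{Comm. Math. Phys.} 34, 1973.
\bibitem{DKMZ} A.~Decelle, F.~Krzakala, C.~Moore and L.~Zdeborov\'a. Asymptotic analysis of the stochastic block model for modular networks and its algorithmic applications. \emph{Phys. Rev. E} 84, 2011.
\bibitem{DM} D.~Dong and T.~McKenzie. Bethe Hessian recovery through the Kesten--Stigum regime. arXiv:2610.41802.
\bibitem{GKS} D.~J.~Gross, I.~Kanter and H.~Sompolinsky. Mean-field theory of the Potts glass. \emph{Phys. Rev. Lett.} 55, 1985.
\bibitem{GLM} L.~Gulikers, M.~Lelarge and L.~Massouli\'e. Non-backtracking spectrum of degree-corrected stochastic block models. arXiv, 2016; \emph{ITCS}, 2017.
\bibitem{KMM} F.~Krzakala, C.~Moore, E.~Mossel, J.~Neeman, A.~Sly, L.~Zdeborov\'a and P.~Zhang. Spectral redemption in clustering sparse networks. \emph{PNAS} 110, 2013.
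\bibitem{LFW} G.~Li, W.~Fan and Y.~Wei. Approximate message passing from random initialization with applications to $\mathbb Z_2$ synchronization. \emph{PNAS} 120, 2023.
\bibitem{Mas} L.~Massouli\'e. Community detection thresholds and the weak Ramanujan property. \emph{STOC}, 2014.
\bibitem{MM} M.~M\'ezard and A.~Montanari. \emph{Information, Physics, and Computation}. Oxford University Press, 2009.
\bibitem{MNS16} E.~Mossel, J.~Neeman and A.~Sly. Belief propagation, robust reconstruction and optimal recovery of block models. \emph{Ann. Appl. Probab.} 26, 2016.
\bibitem{MNS18} E.~Mossel, J.~Neeman and A.~Sly. A proof of the block model threshold conjecture. \emph{Combinatorica} 38, 2018.
\bibitem{SBC} S.~Sarao Mannelli, G.~Biroli, C.~Cammarota, F.~Krzakala, P.~Urbani and L.~Zdeborov\'a. Marvels and pitfalls of the Langevin algorithm in noisy high-dimensional inference. \emph{Phys. Rev. X} 10, 2020.
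\bibitem{Sly} A.~Sly. Reconstruction for the Potts model. \emph{Ann. Probab.} 39, 2011.
\bibitem{SM} L.~Stephan and L.~Massouli\'e. Non-backtracking spectra of weighted inhomogeneous random graphs. \emph{Math. Stat. Learn.} 5, 2022.
\bibitem{YP} Q.~Yu and Y.~Polyanskiy. Ising model on locally tree-like graphs: uniqueness of solutions to cavity equations. arXiv:2211.15242.
\end{thebibliography}
\end{document}
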